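\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[capitalize]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\VA}[1]{\mathsf{VA}(#1)}
\newcommand{\SC}{\mathsf{SC}}

\title{Groups with ET0L word problem are virtually free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the theorem of Muller and Schupp, a finitely generated group has a
context-free word problem if and only if it is virtually free. It has been open
whether further groups appear when context-free grammars are replaced by the
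parallel rewriting of ET0L systems.

We prove that none do: the word problem of a finitely generated group is ET0L
if and only if the group is virtually free. Nothing is assumed about torsion,
presentations, or accessibility. It follows that the word problem is EDT0L if
and only if the group is finite, as conjectured by Ciobanu, Elder, and Ferov.

The proof constructs closed paths in Cayley graphs that run around a large
random tree while keeping their two sides apart. As an application, we show that
among groups and stacked counters, ET0L systems simulate exactly those storage
mechanisms that a pushdown simulates.
\end{abstract}

\section{Introduction}

Many automata with storage can be described by a monoid whose elements are the
storage operations. A basic aim in the study of these \emph{valence automata}
is to read off from the monoid which languages they accept and which methods of
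analysis apply to them.

Downward closures illustrate this. Zetzsche~\cite{ZetzscheStacked} computed them
for stacked counter automata by translating operations on monoids into
operations on language classes. They are also computable for parallel rewriting,
namely for 0L systems~\cite{ABB} and for the indexed
languages~\cite{ZetzscheApproach}, which include the ET0L languages. One would
like to know how much these two families of models have in common. Which storage
mechanisms can be simulated by parallel rewriting?

For groups, this is a well-known question about the \emph{word problem}, the set
of words over the generators that represent the identity. The word problem is
regular exactly for the finite groups~\cite{Anisimov}, context-free exactly for
the virtually free groups~\cite{MullerSchupp,Dunwoody}, and accepted by a blind
counter automaton exactly for the virtually abelian groups~\cite{EKO}. It is a
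long-standing question whether an indexed word problem must be context-free.
Gilman and Shapiro~\cite{GilmanShapiro} proved this for accessible groups and
deterministic nested stack automata with limited erasing. Yuyama~\cite{Yuyama}
excluded $\Z^3$ for the subclass of well-nested multiple context-free languages.
Ciobanu, Elder, and Ferov~\cite[Section~8]{CEF} raised the question for ET0L
languages. For the deterministic subclass EDT0L, they conjectured that only
finite groups occur. Bishop, Elder, Evetts, Gallot, and Levine~\cite{BEEGL}
showed that a group with EDT0L word problem is a torsion group, and left
infinite torsion groups open.

We settle both the ET0L and the EDT0L case. \emph{A finitely generated group has
an ET0L word problem if and only if it is virtually free} (\cref{thm:main}),
\emph{and an EDT0L word problem if and only if it is finite} (\cref{cor:edtol}).
In particular, the word problem is not ET0L for closed hyperbolic surface
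groups, lamplighter groups, or infinite torsion groups such as Grigorchuk's
group. We do not settle the question for all indexed languages.

Our starting point is an observation that is central to~\cite{ZetzscheStacked}:
if a grammar generates only words with a fixed value in a group, then each
nonterminal has a value of its own. In an ET0L system, these values change from
one stage of a derivation to the next, but each stage offers only boundedly many
of them. We construct a word that needs more. The difficulty is to do so in a
group about which almost nothing is known. For this, we combine random Toeplitz
sequences with a variant of the coarse Menger theorem for two
paths~\cite{AHJKW,GP}.

\Cref{sec:prelim} fixes notation. \Cref{sec:derivations} contains what we need
about derivations and disposes of groups containing $\Z^2$. \Cref{sec:rays}
introduces the random sequences, from which \cref{sec:tours} builds the
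difficult words. The main theorem is proved in \cref{sec:main} and applied to
storage mechanisms in \cref{sec:storage}. Two geometric lemmas are proved in the
appendix.

\section{Preliminaries}\label{sec:prelim}

\subparagraph*{ET0L systems}
An \emph{ET0L system} consists of an alphabet $V$, a set $S\subseteq V$ of
terminals, a start symbol $A_0\in V$, and finitely many \emph{tables}. A table
is a substitution that maps each symbol to a finite nonempty subset of $V^*$. A
\emph{derivation} is a sequence $A_0=w_0,w_1,\ldots,w_m$ in which each $w_{t+1}$
lies in $\sigma(w_t)$ for some table $\sigma$. The system generates the
derivable words in $S^*$. It is an \emph{EDT0L system} if all tables are
morphisms. The ET0L languages include the context-free languages and are closed
under rational transductions~\cite{RS}. Restricting the sequence of tables to a
regular set does not increase the power of EDT0L systems~\cite{Asveld}.

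\subparagraph*{Valence automata}
In a \emph{valence automaton} over a monoid $M$, each edge carries an input word
and an element of $M$. A run from the initial state to a final state is
accepting if its monoid elements multiply to $1$. The accepted languages form
the class $\VA{M}$. Let $\B=\langle a,\bar a\mid a\bar a=1\rangle$. The class
$\SC$ of \emph{stacked counters} consists of the monoids obtained from the
trivial one by the operations $M\mapsto M\times\Z$ and $M\mapsto\B*M$
\cite{ZetzscheStacked}. For a monoid with a finite generating set, the
\emph{identity language} is the set of words that evaluate to $1$. For a group,
this is the word problem. By closure under inverse morphisms, having an ET0L
word problem is independent of the generators and passes to finitely generated
subgroups.

\subparagraph*{Cayley graphs}
We identify a group $G$ with its Cayley graph for a finite symmetric generating
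set. We write $|g|$ for the word length, $d(x,y)=|x^{-1}y|$ for the distance,
and $B(z,r)$ for closed balls. \emph{Translates} are left translates. A
\emph{path} $P$ is a sequence of points $P(0),P(1),\ldots$ in which consecutive
points have distance at most $1$. Subpaths are written $P[i,j]$. A cycle is
\emph{isometric} if distances along the cycle agree with $d$. The group is
\emph{one-ended} if the complement of each ball has exactly one infinite
component.

A \emph{gauge} is a nondecreasing function $\lambda\ge1$ with
$\log\lambda(h)=o(h)$. A path $P$ is \emph{$\lambda$-tame} if
$d(P(i),P(j))\le h$ implies $|i-j|\le\lambda(h)$.

We use three classical facts.
\begin{enumerate}[(F1)]
\item A finitely presented group that is not virtually free has a finitely
generated one-ended subgroup. This follows from accessibility~\cite{Dunwoody};
see~\cite[Section~2]{GilmanShapiro}.
\item A finitely generated virtually nilpotent group is virtually cyclic or
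contains $\Z^2$.
\item Let $H$ be a group that is not virtually nilpotent. Let $\nu$ be a
symmetric probability distribution whose support is finite, contains $1$, and
generates $H$. Then for every $c$, the product of $t$ independent samples of
$\nu$ equals $1$ with probability $O(t^{-c})$. This combines Gromov's
theorem~\cite{Gromov,DW} with Varopoulos' bound~\cite[Chapter~VI]{VSC}.
\end{enumerate}

\section{Derivations of identity words}\label{sec:derivations}

Consider an ET0L system and a morphism into a group that maps every generated
word to $1$. Let $N$ bound both $|V|$ and the lengths of the words in the
tables.

Fix a derivation $w_0,\ldots,w_m=w$ of a nonempty terminal word. The
\emph{positions} of $w$ are the numbers $0,\ldots,|w|$, placed between its
letters. The \emph{value} of an interval $[p,p']$ is the image in the group of
the factor between $p$ and $p'$. Each occurrence of a symbol in $w_t$ generates
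a factor of $w$. We call the corresponding interval an \emph{arc of stage $t$}
and its endpoints \emph{cut points of stage $t$}. The arcs of one stage have
disjoint interiors, and a cut point remains one at all later stages. At stage
$0$, only $0$ and $|w|$ are cut points. At the last stage, all positions are.

The first part of the next lemma is the observation mentioned in the
introduction. The second uses the idea of Gilman's shrinking
lemma~\cite{Gilman}.

\begin{lemma}\label{lem:arcs}
There is a number $k\ge2$, depending only on the system, such that the following
hold at every stage of every such derivation.
\begin{enumerate}[(i)]
\item The arcs have at most $N$ distinct values.
\item Each arc belongs to a set of at most $k$ arcs whose values, multiplied
from left to right, give $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
If a symbol occurs twice in $w_t$, we can rewrite the first occurrence in the
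same way as the second. The result is again a generated word, so cancellation
shows that the two arcs have the same value. This proves (i).

For (ii), consider all derivable words over $V$ with one marked letter. By
Higman's lemma~\cite{Higman}, there is a $k$ such that each of them has one of
length at most $k$ as a scattered subword. Mark the given occurrence in $w_t$
and take such a subword. Continue its derivation with the tables that follow
stage $t$, rewriting each letter like its counterpart in $w_t$. This generates
the concatenation of the corresponding factors of $w$, whose value is therefore
$1$.
\end{proof}

Part (i) already excludes two counters. The proof uses a padding technique that
goes back to Latteux~\cite{Latteux}.

\begin{proposition}\label{prop:counters}
If $M_1,M_2\in\{\B,\Z\}$, then the identity language of $M_1\times M_2$ is not
ET0L.
\end{proposition}
\begin{proof}
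Let $a,\bar a$ generate $M_1$ and let $b,\bar b$ generate $M_2$. Suppose there
is an ET0L system for the identity language. \Cref{lem:arcs} applies with values
in $\Z^2$. We show that the identity language $K$ of $M_1$ is EDT0L. This is
false for $\B$ by~\cite[Theorem~6.3.2]{Rozoy} and for $\Z$ by~\cite{BEEGL}.

For a word $x_1\cdots x_n\in K$ of length $n\ge2$, take a derivation of
\[ x_1b^2x_2b^4\cdots x_nb^{2^n}\bar b^{\,2^{n+1}-2}. \]
Call an arc \emph{heavy} if it contains at least two of the letters $x_i$.
Consider the heavy arcs of one stage that do not contain $x_n$. If $x_i$ is the
last such letter in one of them, then this arc contains fewer than $2^{i+1}$
letters $b$, whereas each later one contains at least $2^{i+1}$. Their values
are thus distinct, and each stage has at most $N+1$ heavy arcs.

We define a finite automaton whose edges carry morphisms. These fix $a,\bar a$
and act on variables $Y_1,\ldots,Y_{N+1}$. A state is a pair $(u,\Omega)$ with
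$u\in V^*$, $|u|\le N+1$, and
$\Omega\subseteq V\times\{a,\bar a,\varepsilon\}$. A pair $(A,x)\in\Omega$ is an
obligation to derive from $A$ a word whose projection to $\{a,\bar a\}$ is $x$.
The initial state is $(A_0,\emptyset)$. A state is final if $u=\varepsilon$ and
each obligation consists of a terminal and its projection. An edge from
$(A_1\cdots A_p,\Omega)$ to $(u',\Omega')$ is given by a table $\sigma$ and the
following data.
\begin{itemize}
\item For each $(A,x)\in\Omega$, a word $B_1\cdots B_j\in\sigma(A)$ and pairs
$(B_i,y_i)\in\Omega'$ with $x=y_1\cdots y_j$.
\item Words $z_i\in\sigma(A_i)$, a selection of letters of $z_1\cdots z_p$ that
spells $u'$, and, for each unselected occurrence of a letter $B$, a pair
$(B,y)\in\Omega'$.
\end{itemize}
Its morphism maps $Y_i$ to $z_i$, where the $j$-th selected letter of
$z_1\cdots z_p$ is replaced by $Y_j$ and each unselected letter by its $y$.

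Every accepting path describes a derivation of the ET0L system and maps $Y_1$ to
the projection of the derived word, which lies in $K$. Conversely, selecting the
heavy arcs in the derivation above gives a path that produces $x_1\cdots x_n$.
After adding the empty word, we have an EDT0L system with regular control
for~$K$.
\end{proof}

\section{Generic rays}\label{sec:rays}

In this section, the next one, and the appendix, \emph{$G$ is a finitely
generated group that does not contain $\Z^2$ and is one-ended or not finitely
presented}. We first find large regions of $G$ that no small ball separates.

\begin{lemma}\label{lem:regions}
For each $r\ge1$, there are a connected set $X_r\subseteq G$, a subgroup
$H_r\subseteq X_r$, and a number $\delta_r$ such that
\begin{enumerate}[(i)]
\item $H_r$ is finitely generated, is not virtually nilpotent, and acts on $X_r$
by translations with finitely many orbits;
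\item for each $z\in G$, the set $X_r\setminus B(z,\delta_r)$ lies in one
component of $G\setminus B(z,r)$.
\end{enumerate}
If $G$ is not one-ended, we can moreover choose isometric cycles
$C_1,C_2,\ldots$, with lengths tending to infinity, such that $C_m\subseteq X_r$
for $m\ge r$.
\end{lemma}
\begin{proof}
If $G$ is one-ended, take $X_r=H_r=G$ and use (F2). Otherwise, $G$ is not
finitely presented. A closed path that is not isometric splits into two shorter
ones, so there are arbitrarily long isometric cycles. Take a sequence of them
through $1$, with increasing lengths, and fix $r$.

An \emph{orientation} $o$ selects for each $z\in G$ a component $o(z)$ of
$G\setminus B(z,r)$. The group acts on orientations by $(go)(z)=g\,o(g^{-1}z)$.
Put
\[ X_o=\{x\in G\mid x\in o(z)\text{ for all $z$ with }d(x,z)>3r\}. \]
Only finitely many orientations satisfy $1\in X_o$, because they are determined
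outside $B(1,3r)$. Every long isometric cycle $C$ lies in some $X_o$. Indeed, if
$C$ meets $B(z,r)$ in a point $y$, then deleting from $C$ the points within
distance $2r$ of $y$ leaves a path that avoids $B(z,r)$ and contains
$C\setminus B(z,3r)$.

Pass to a subsequence of cycles that lie in the same $X_o$. Let $X_r$ be the
component of $1$ in $X_o$, and let $H_r$ be the group of all $g$ with $go=o$ and
$gX_r=X_r$. Then (ii) holds with $\delta_r=3r$. If $x,y\in X_r$ satisfy
$x^{-1}o=y^{-1}o$, then $yx^{-1}\in H_r$. Hence $H_r$ acts freely and with
finitely many orbits on the connected graph $X_r$. It is therefore finitely
generated and quasi-isometric to $X_r$.

Suppose $H_r$ is virtually cyclic. Then there is a quasi-isometric embedding
$f\colon X_r\to\Z$. For a point $x$ on one of our cycles $C$, let $x'$ be the
point $\lfloor|C|/2\rfloor$ steps ahead. The numbers $f(x)-f(x')$ sum to zero
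and change by a bounded amount in each step. One of them is thus bounded
independently of $C$, which is impossible for long $C$. Now (F2) gives (i). A
diagonal argument over $r$ gives the last statement.
\end{proof}

We define an auxiliary set $Z\subseteq G$. If $G$ is one-ended, let $Z=\{1\}$.
Otherwise, mark on each $C_m$ three points $z_{m,1},z_{m,2},z_{m,3}$, spaced as
evenly as possible, and let $Z$ be the union of all $z_{m,i}^{-1}C_m$. After
passing to a subsequence, we may assume that $z_{m,i}^{-1}C_m\cap B(1,\ell)$ is
the same for all $m\ge\ell$. In both cases,
\begin{equation}\label{eq:Z}
1\in Z\qquad\text{and}\qquad|Z\cap B(1,\ell)|=O(\ell^2).
\end{equation}

\subparagraph*{Random Toeplitz sequences}
We need paths whose long segments satisfy no accidental relations. Ordinary
random walks are unsuitable, since any two of them share arbitrarily long
factors. We therefore use sequences that have few factors, but in which each
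long factor contains many independent choices.

For each $r$, fix a distribution $\nu_r$ on $H_r$ as in (F3), with
$\nu_r(1)\ge\frac12$. The \emph{level} of an integer $p\ge1$ is the largest $j$
such that $2^j$ divides $p$. Two integers are \emph{equivalent} if they have the
same level $j$ and are congruent modulo $2\cdot4^j$. A \emph{sequence of type
$r$} is a random sequence $\xi(1),\xi(2),\ldots$ obtained by drawing one
independent sample of $\nu_r$ for each equivalence class. We draw countably
infinitely many sequences of each type, all independently.

Let $\Lambda$ be a finite set of these sequences. A \emph{$\Lambda$-product} is
an expression
\[ c_0g_1c_1\cdots g_qc_q, \]
in which the \emph{constants} $c_i$ are elements of $G$ and each \emph{factor}
$g_i$ has the form $(\xi(p+1)\cdots\xi(p+\ell))^{\pm1}$ with $\xi\in\Lambda$.
Here $\ell\ge1$ is the \emph{length} of the factor. A factor is \emph{private}
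if no other factor is taken from the same sequence.

\begin{lemma}[Genericity]\label{lem:generic}
With probability one, for every finite $\Lambda$ and every $C\ge1$ there is a
gauge $\lambda$ with the following property. Suppose a $\Lambda$-product has at
most $C$ factors, one of its longest factors is private and has length $\ell$,
and its constants satisfy $|c_i|\le C(1+\log\ell)$. If the product has distance
at most $h$ from $Z$, then $\ell\le\lambda(h)$.
\end{lemma}
\begin{proof}
Let $x_1,\ldots,x_t$ be independent samples of $\nu_r$. For arbitrary
$y_0,\ldots,y_t\in G$, we have
\begin{equation}\label{eq:holder}
\Pr[y_0x_1y_1\cdots x_ty_t=1]\le\Pr[x_1\cdots x_t=1].
\end{equation}
To see this, let $\tau$ be the canonical trace of the von Neumann algebra of
$G$, which extracts the coefficient of $1$. The element $A=\sum_g\nu_r(g)g$ is
positive, because $\nu_r$ is symmetric and $\nu_r(1)\ge\frac12$. Group elements
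are unitary. H\"older's inequality for traces~\cite{FK} thus gives
$\tau(y_0Ay_1\cdots Ay_t)\le\|A\|_t^t=\tau(A^t)$, which is \eqref{eq:holder}.

Fix $\Lambda$, $C$, and $\ell$, and let $m$ be minimal with $2^m\ge\ell$. Among
$\ell$ consecutive integers, at most one has level $m$ or more. The classes of
the others do not change under shifts by multiples of $4^m$. Hence each factor
of length at most $\ell$ arises from one that starts at an index at most
$4^m\le4\ell^2$ by overwriting at most one entry with a prescribed element of
the support. So there are $\ell^{O(1)}$ descriptions of factors. There are also
$\ell^{O(1)}$ choices of constants. Since the product has word length $O(\ell)$,
\eqref{eq:Z} leaves $\ell^{O(1)}$ elements of $Z$ that it could equal.

Fix all these choices, and let $j$ be minimal with $4^j\ge\ell$. In the private
factor of length $\ell$, the indices of level $j$ are pairwise inequivalent and
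occur at intervals of $2^{j+1}\le4\sqrt\ell$. Therefore, at least
$\sqrt\ell/4-2$ samples occur exactly once in the whole product. Condition on
all other samples. By \eqref{eq:holder} and (F3), the probability of obtaining
the chosen element of $Z$ decays faster than every power of $\ell$.

By the Borel--Cantelli lemma, almost surely there are bounds $\ell_0(C)$, for
all $\Lambda$ and all integers $C$, such that $\ell\le\ell_0(C)$ whenever the
product lies in $Z$. If the product has distance at most $h$ from $Z$, we absorb
the difference into the last constant. For every integer $C'\ge1$, we then have
$h>C'\log\ell$ or $\ell\le\ell_0(C+C')$. Thus
$\lambda(h)=\inf_{C'}\max\{\ell_0(C+C'),e^{h/C'}\}$ is a suitable gauge.
\end{proof}

From now on, we fix an outcome for which \cref{lem:generic} holds. For each $r$,
choose paths in $X_r$ of a common length $\kappa_r$ from $1$ to the elements of
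the support of $\nu_r$. Concatenating translates of these paths turns a sequence
of type $r$ into an infinite path in $X_r$, its \emph{ray}. The portion that
belongs to one entry is a \emph{step}; it begins and ends in $H_r$. By
\cref{lem:generic}, every ray is tame for some gauge. Moreover, distinct rays
\emph{diverge}: for each $h$, only finitely many points of one are within
distance $h$ of the other.

\section{Tours}\label{sec:tours}

We now construct the words that no ET0L system can handle. Let $T$ be a finite
rooted tree of maximal degree at most three, with a linear order on its
vertices. We regard each edge as a closed segment that consists of $\mu\ge9$
\emph{blocks} of length $1$. Two paths in $T$ \emph{overlap} if they share a
segment of positive length.

\begin{definition}
A \emph{tour} of $T$ is a word $w$ with value $1$ in $G$, together with a map
$\pi$ from its positions to points of $T$ and a division of $w$ into nonempty
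factors, called \emph{passes}. The passes correspond, in order, to the moves of
a depth-first traversal of $T$, so that each edge has two of them. The positions
of a pass, including its two ends, are mapped into its edge. Its ends are mapped
to the vertices at which the move begins and ends.
\end{definition}

The \emph{shadow} of an interval $[p,p']$ is the path in $T$ between $\pi(p)$
and $\pi(p')$. The interval is \emph{open} if its shadow has length at least
$2$, and \emph{closed} otherwise. Two passes are \emph{remote} if they are
neither equal nor cyclically consecutive. A \emph{neck} is a closed interval
together with two remote passes that contain its respective endpoints. The edges
of these passes are equal or adjacent. The \emph{range} of the neck is the
smallest interval of the vertex order that contains the ends of both edges.

\begin{proposition}[Tours]\label{prop:tour}
For all $T$, $\mu$, and $k$, there is a tour with the following properties.
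\begin{enumerate}[(T1)]
\item Suppose a product of values or inverse values of at most $k$ intervals
equals $1$. Then each block contained in the shadow of one of them overlaps the
shadow of another one.
\item No three necks with pairwise disjoint ranges have the same value.
\end{enumerate}
\end{proposition}

\subparagraph*{Outline of the construction}
For (T1), it would suffice to spell a separate random sequence along each block
and to walk back along the same path. But then the walk around each subtree
would have value $1$. To obtain (T2), we keep the two passes of an edge apart,
by a distance that grows rapidly with the vertex order. This requires one lemma
for the edges and one for the vertices.

The first is a variant of the coarse Menger theorem for two
paths~\cite{AHJKW,GP}. In addition to being far from each other, our two paths
must stay close to a given one. The proof is in \cref{app:corridor}.

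\begin{lemma}[Corridors]\label{lem:corridor}
For every integer $\omega\ge1$ and every gauge $\lambda$, there is a $D$ with
the following property. Let $P=P[0,m]$ be a $\lambda$-tame path in a translate
of $X_{700\omega}$. Let $s,s'$ be indices such that $s$, $s'-s$, and $m-s'$ are
at least $D$. Let $x,y\in G$ satisfy
\[ d(x,P)=d(x,P(s))\ge D,\qquad d(y,P)=d(y,P(s'))\ge D. \]
Call $P[s,s']$ the \emph{core}. The \emph{arms} of the points $P(0)$, $P(m)$,
$x$, $y$ are $P[0,s]$, $P[s',m]$, and fixed geodesics from $P(s)$ to $x$ and
from $P(s')$ to $y$, respectively.

Then there are two paths from $\{P(0),x\}$ to $\{P(m),y\}$ whose distance from
each other exceeds $\omega$. Each stays within distance $D$ of the union of the
core and the arms of its own two endpoints.
\end{lemma}

At a vertex, we need a wide triangle from which three corridors can leave.

\begin{definition}
A \emph{$\rho$-junction} consists of infinite paths $P_1,P_2,P_3$ with starting
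points $a_i=P_i(0)$, indices $s_i$, points $x_i$, and three finite paths called
\emph{sides}, such that:
\begin{enumerate}[(J1)]
\item each side joins a point of $\{a_i,x_i\}$ to a point of $\{a_j,x_j\}$ with
$i\ne j$, and each of the six points is used once;
\item the side ending in $x_i$ has distance $\rho$ from $P_i$, and
$d(x_i,P_i(s_i))=\rho$;
\item the side ending in $a_i$ has distance at least $4\rho$ from
$P_i[s_i,\infty)$;
\item the remaining side has distance at least $4\rho$ from $P_i$, and any two
sides and any two of the $P_i$ have distance at least $4\rho$.
\end{enumerate}
\end{definition}

The next lemma is proved in \cref{app:junction}. It is essential that its gauges
do not depend on $\rho$.

\begin{lemma}[Junctions]\label{lem:junction}
Each sequence $\xi$ has a gauge $\lambda_\xi$ such that the following holds. Let
$\xi_1,\xi_2,\xi_3$ be distinct sequences of types $r_1,r_2,r_3$, and let
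$\rho\ge1$ be an integer. Then there is a $\rho$-junction in which each $P_i$ is
$\lambda_{\xi_i}$-tame, lies in $X_{r_i}$, and consists of a finite
\emph{prefix} followed by an $H_{r_i}$-translate of a tail of the ray of
$\xi_i$.
\end{lemma}

By extending the prefixes, we may assume that these tails begin at the start of
a step. The \emph{body} of the junction is the finite set formed by the sides,
the prefixes, the paths $P_i[0,s_i]$, and fixed geodesics from $P_i(s_i)$ to
$x_i$.

\begin{proof}[Proof of \cref{prop:tour}]
Let $F(\Lambda,\Delta)$ be the set of values of $\Lambda$-products in which all
factors are private and all constants have word length at most $\Delta$. If
$\Lambda_1$ and $\Lambda_2$ are disjoint, then
$F(\Lambda_1,\Delta)\cap F(\Lambda_2,\Delta)$ is finite. Indeed, a common
element yields a product with value $1$ and private factors, whose lengths are
bounded by \cref{lem:generic}.

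\emph{Choices.} We treat the vertices in increasing order. At a vertex $v$, we
do the following.
\begin{enumerate}
\item Let $\Delta$ be the number $\Delta_u$ of the preceding vertex $u$, or $0$
if there is none. Choose an integer $\omega_v\ge1$ that exceeds all earlier
$\omega_u$. It must also exceed the word lengths of all elements of
$F(\Lambda_1,\Delta)\cap F(\Lambda_2,\Delta)$, for all disjoint sets
$\Lambda_1,\Lambda_2$ of sequences used so far.
\item For each edge $e$ at $v$ that has not been treated, put
$\omega_e=\omega_v$. Assign fresh sequences of type $700\omega_e$ to its $\mu$
blocks, and call their set $\Lambda_e$. As we check below, $\Lambda_e$ alone
determines a gauge $\lambda_e$ for the path along $e$. Let $D_e$ be the constant
of \cref{lem:corridor} for $\omega_e$ and $\lambda_e$.
\item Choose $\rho_v\ge4(D_e+\omega_e)$ for all edges $e$ at $v$. Take a
$\rho_v$-junction for the sequences of the blocks at $v$, adding fresh sequences
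if $v$ has degree less than three.
\item Let $\Delta_v$ be ten times the sum of all numbers $D_e$, all step lengths
$\kappa_r$, and all diameters of bodies that have occurred so far.
\end{enumerate}
After all these choices, let $n$ be sufficiently large.

\emph{Assembly.} For an edge $e=\{u,v\}$, we form a path $P_e$. It starts with
the prefix of the appropriate path $P_i$ of the junction at $u$ and the next $n$
steps of $P_i$. For each of the $\mu-2$ inner blocks, it continues with a
translate of the first $n$ steps of that block's ray. It ends with the reverse
of the prefix and the next $n$ steps of the appropriate path at $v$. Since $T$
is a tree, we can translate the junctions one after another so that these parts
fit together. Each block now corresponds to $n$ steps. With $r=700\omega_e$, the
parts are joined at points of one coset of $H_r$, so $P_e$ lies in a translate
of $X_r$.

To check tameness, consider a subpath of $P_e$ whose endpoints have distance at
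most $h$. If it lies in the part contributed by one junction,
\cref{lem:junction} bounds its length. Otherwise, it spells a
$\Lambda_e$-product with private factors. Either the constants have word length
at most $\kappa_r$, or the subpath enters a prefix. In the latter case it
contains a factor of length $n$, and the constants have word length at most
$\log n$. In both cases, \cref{lem:generic} bounds the longest factor in terms
of $h$, and the length of the subpath is at most linear in the length of that
factor. This gives a gauge $\lambda_e$ that depends only on $\Lambda_e$.

By (J2), (J3), and tameness, \cref{lem:corridor} applies to $P_e$ with the
indices $s_i$ and points $x_i$ of the two junctions. Call the resulting paths
the \emph{strands} of $e$. If a path $P_i$ of a junction belongs to no edge,
join $a_i$ to $x_i$ through $P_i[0,s_i]$ and the geodesic in the body. Together
with the strands and sides, this gives a single closed path, which follows a
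depth-first traversal of $T$. Its portions between consecutive strands are
called \emph{corners}. A pass consists of a strand and the following corner. The
word $w$ is read along this closed path, omitting stationary moves.

We let $\pi$ map each corner to its vertex. Any other point on a strand of $e$
is close to the boundary of some step of $P_e$, and we map it to the point of
$e$ that corresponds to a nearest one. The value of an interval is then a
product with \emph{one factor for each block that overlaps its shadow}. The
length of this factor is $n$ times the length of the overlap. The constants are
bounded independently of $n$. If the interval is a neck whose range ends at or
before $v$, they have word length at most $\Delta_v$.

\emph{Property (T1).} A violation of (T1) yields a product with value $1$,
boundedly many factors of length at most $n$, bounded constants, and a private
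factor of length $n$. For large $n$, this contradicts \cref{lem:generic}.

\emph{Separation.} We claim that remote passes of edges $e,e'$ have distance
greater than $\min(\omega_e,\omega_{e'})$ in $G$. Suppose two of their points
are at most that far apart. They lie on different strands, on different corners,
or on a strand and a corner at which it does not end. They cannot lie on the two
strands of one edge, by \cref{lem:corridor}. By \cref{lem:generic}, the shadow
between them covers a number of steps bounded independently of $n$. So both
pieces belong to the junction at some vertex $v$, and both points are at bounded
distance from its body.

For large $n$, tameness shows that the parts of the edge paths beyond the blocks
at $v$, and the arms at the other ends, are too far away to matter. Write
$\rho=\rho_v$. By \cref{lem:corridor}, if one of our points is on the strand
ending in $a_i$, it is within distance $\rho/4$ of $P_i$. If it is on the strand
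ending in $x_i$, it is within distance $5\rho/4$ of $P_i[s_i,\infty)$. A point
of a corner lies on a side or within distance $\rho$ of an unused $P_i$. In each
case, (J2)--(J4) show that the two points have distance at least $3\rho/4$. This
contradicts the choice of $\rho_v$.

\emph{Property (T2).} Suppose three necks with ranges $I_1<I_2<I_3$ have the
value $g$. Let $v$ be the least vertex of $I_3$ and let $u$ be its predecessor
in the order. The first two necks involve disjoint sets of edges, all treated
before $v$. Hence $g\in F(\Lambda_1,\Delta_u)\cap F(\Lambda_2,\Delta_u)$ for
disjoint sets $\Lambda_1,\Lambda_2$ of earlier sequences, and $|g|<\omega_v$.
Separation, applied to the third neck, gives $|g|>\omega_v$.
\end{proof}

\section{Groups with ET0L word problem}\label{sec:main}

\begin{theorem}\label{thm:main}
A finitely generated group has an ET0L word problem if and only if it is
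virtually free.
\end{theorem}

Virtually free groups have context-free word problems~\cite{MullerSchupp}. For
the converse, suppose $G$ has an ET0L word problem and is not virtually free. By
\cref{prop:counters}, it does not contain $\Z^2$. If $G$ is finitely presented,
we use (F1) to replace it by a one-ended subgroup. Thus \cref{prop:tour} applies
to $G$. Fix an ET0L system for its word problem, take $N$ and $k$ as in
\cref{lem:arcs}, and put $\mu=3k+9$.

Take the complete binary tree of height $N+2(8N+1)$ and call its vertices
\emph{main vertices}. The tree $T$ is obtained by inserting four new vertices
into each edge. The \emph{zone} of a main vertex consists of all vertices at
most two edges away from it. The zones partition the vertices of $T$. We order
them as in an in-order traversal: left subtree, main vertex, right subtree.
Inside a zone, the order is arbitrary. For a main vertex $v$, let $T_v$ be the
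subtree of $T$ rooted at $v$, and let $I_v$ be the union of the zones of its
main vertices. Then $I_v$ is an interval of the order.

Take a tour of $T$ as in \cref{prop:tour} and a derivation of its word. At a
given stage, a pass is \emph{cut} if it contains a cut point, and \emph{intact}
otherwise. An edge is \emph{touched} if it contains an endpoint of the shadow of
an open arc. We first bound what a single stage can hold.

\begin{lemma}\label{lem:few}
At each stage, at most $6N$ edges are touched. Moreover, a family of necks that
are arcs of this stage and have pairwise disjoint ranges has at most $2N$
members.
\end{lemma}
\begin{proof}
The second statement follows from (T2) and \cref{lem:arcs}(i). For the first,
consider two open arcs with the same value. A path of length at least $2$
contains a block. By (T1), the two shadows therefore overlap, and each extends
by less than $2$ beyond either end of the common part. So each endpoint of one
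shadow is within distance $4$ of an endpoint of the other. By
\cref{lem:arcs}(i), the endpoints of all shadows of open arcs lie in $2N$ balls
of radius $4$. As $\mu\ge9$, each ball meets at most three edges.
\end{proof}

Next, we show that between a cut pass and an intact one, there is always a
touched edge or a suitable closed arc.

\begin{lemma}\label{lem:boundary}
At some stage, consider a path of untouched edges whose first edge has a cut
pass and whose last edge has an intact pass. Then there are equal or consecutive
edges $e,f$ on the path and a closed arc that has an endpoint in a pass of $e$
and contains a pass of $f$ in its interior. All passes of edges strictly below
$f$ are intact.
\end{lemma}
\begin{proof}
Suppose a closed arc contains a pass of an edge $f$ in its interior. One of its
endpoints then lies outside the portion of the tour that covers $f$ and the
subtree below it. Since the shadow is shorter than an edge, the other endpoint
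is not mapped to the lower end of $f$ or below. So the arc extends over the
whole subtree and into the other pass of $f$. In particular, the last statement
follows from the others.

Assume first that some edge $f$ of the path has one intact pass and one cut
pass. Let $J$ be the arc that contains the intact one. If $J$ is closed, it ends
in the cut pass by the preceding paragraph, and we take $e=f$. Suppose $J$ is
open. As $f$ is untouched, one endpoint of $J$ lies between the two passes of
$f$ and the other lies outside. Its shadow thus contains $f$. By
\cref{lem:arcs}(ii) and (T1), there are fewer than $k$ other arcs such that each
block of $f$ overlaps one of their shadows. Since $\mu>3k$, the shadow of one
such arc $J'$ overlaps four blocks of $f$. Then $J'$ is open, and as $f$ is
untouched, its shadow extends beyond both ends of $f$. Hence $J'$ contains a
pass of $f$ in its interior. This cannot be the pass inside $J$, so both passes
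are intact, a contradiction.

Otherwise, there are consecutive edges $e,f$ such that both passes of $e$ are
cut and both passes of $f$ are intact. Their common vertex has degree at most
three, and degree two if it is the root. So some pass of $f$ is next to a pass
of $e$ in the word. The arc that contains the former has an endpoint in the
latter. It is closed because $e$ is untouched.
\end{proof}

It remains to find a stage that exceeds the bounds of \cref{lem:few}. The
induction follows the classical lower bound for searching a
tree~\cite{Parsons}. Heights, children, and grandchildren refer to the binary
tree of main vertices.

\begin{proof}[Proof of \cref{thm:main}]
We claim that for each main vertex $v$ of height $N+2j$, there is a stage at
which
\begin{enumerate}[(a)]
\item $T_v$ has both a cut pass and an intact pass, and
\item for some $j_1+j_2\ge j$, there are $j_1$ touched edges in $T_v$, and $j_2$
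arcs that are necks with pairwise disjoint ranges inside $I_v$.
\end{enumerate}
For the root, we have $j=8N+1$, which contradicts \cref{lem:few}.

For $j=0$, take the first stage at which a pass of $T_v$ is cut. At the stage
before, all passes of $T_v$ lie in the interior of one arc. This arc receives
fewer than $N$ new cut points, each of which cuts at most two passes. Since
$T_v$ has more than $2N$ passes, (a) holds.

For $j>0$, the induction hypothesis gives a stage for each of the four
grandchildren of $v$. Let $v_1$ be one with the earliest stage $t_1$. Let $u$ be
the child of $v$ that is not above $v_1$. Name its children $v_2,v_3$ so that
their stages satisfy $t_1\le t_2\le t_3$. We show that $t_2$ is as required for
$v$. Condition (a) is inherited from $v_2$.

At stage $t_2$, some edge of $T_{v_1}$ has a cut pass and some edge of $T_{v_3}$
has an intact pass. The path from the first edge to the second lies in $T_v$ and
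has no edge in $T_{v_2}$. If one of its edges is touched, we add it to those
counted for $v_2$ and obtain (b).

Otherwise, \cref{lem:boundary} provides edges $e,f$ and a closed arc $J$. No
pass strictly below $f$ is cut. So $f$ lies above neither the first edge of the
path nor $T_{v_2}$. Hence $f$ is the first edge, or it lies below $u$ on the
side of $v_3$. In particular, $e$ is not incident to the root. Since $J$
contains a pass in its interior, its endpoints lie in remote passes. It is thus
a neck, whose edges are $e$ and an edge equal or adjacent to $e$.

If $f$ is the first edge, the range of $J$ lies in $I_{v_1}$. Otherwise, it lies
in the union of $I_{v_3}$ and the zone of $u$, which is an interval. In both
cases, the range is contained in $I_v$ and disjoint from $I_{v_2}$. Adding $J$
to the necks counted for $v_2$ gives (b).
\end{proof}

This also proves Conjecture~8.2 of Ciobanu, Elder, and Ferov~\cite{CEF}.

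\begin{corollary}\label{cor:edtol}
A finitely generated group has an EDT0L word problem if and only if it is
finite.
\end{corollary}
\begin{proof}
Finite groups have regular word problems, and regular languages are EDT0L. A
group with EDT0L word problem is a torsion group by~\cite{BEEGL} and virtually
free by \cref{thm:main}. It is therefore finite.
\end{proof}

\section{Storage mechanisms}\label{sec:storage}

We return to the question of which storage mechanisms parallel rewriting can
simulate.

\begin{theorem}\label{thm:storage}
Let $M$ be an arbitrary group or a member of $\SC$. Then all languages in
$\VA{M}$ are ET0L if and only if they are all context-free.
\end{theorem}
\begin{proof}
Suppose all languages in $\VA{M}$ are ET0L. They include the identity language
of each finitely generated submonoid of $M$.

If $M$ is a group, its finitely generated subgroups are virtually free by
\cref{thm:main}, so their word problems are context-free. Each language in
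$\VA{M}$ is the image of one of them under a rational transduction and is thus
context-free.

Let $M\in\SC$. Every nontrivial member of $\SC$ contains $\B$ or $\Z$. By
\cref{prop:counters}, the construction of $M$ therefore never applies the
operation $M'\mapsto M'\times\Z$ to a nontrivial monoid. So $M$ is a free
product of copies of $\B$ and at most one copy of $\Z$. Each factor yields only
context-free languages. Since $\VA{M_0*M_1}$ is contained in the algebraic
extension of $\VA{M_0}\cup\VA{M_1}$~\cite{ZetzscheSilent}, free products
preserve this property.

The converse holds because context-free languages are ET0L.
\end{proof}

The proof of \cref{thm:main} does not extend directly to indexed grammars. In an
ET0L derivation, all unfinished subtrees share the $N$ values of the current
stage. In an indexed grammar, each branch can extend its own stack and so obtain
values of its own. Whether every group with an indexed word problem is virtually
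free is left open.

\appendix
\crefalias{section}{appendix}

\section{Proof of \cref{lem:corridor}}\label{app:corridor}

Put $r=700\omega$. In this proof, \emph{bounded} means bounded in terms of $G$,
$\omega$, and $\lambda$. We take $D$ sufficiently large in comparison with all
these bounds. We first straighten $P$, then collect detours around it, and
finally alternate between the straightened path and the detours. The use of
intervals and joints in Steps~4--6 follows the proof of the two-path theorem by
Nguyen, Scott, and Seymour~\cite{NSS}.

The following device keeps all constructions close to $P$. Fix $L>0$ and a
finite family $(W_i)$ of nonempty sets such that each ball of radius $h$ meets
$W_i$ for at most $\lambda'(h)$ indices $i$, where $\lambda'$ is a gauge. A
point $u$ is \emph{supported} by an index set $I$ if
\[ 2^{-d(u,z)/L}\le\sum_{i\in I}2^{-d(W_i,z)/L}\qquad\text{for all }z\in G. \]
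Points of $W_i$ are supported by each set containing $i$. Moreover:
\begin{enumerate}[(S1)]
\item If $u$ is within distance $L$ of two points that are supported by disjoint
sets $I$ and $I'$, then $u$ is supported by $I\cup I'$. Indeed, the left-hand
side for $u$ is at most twice that for either point.
\item If $u$ is supported by $I$, then its distance $h_0$ from
$\bigcup_{i\in I}W_i$ is bounded in terms of $\lambda'$ and $L$. Indeed, taking
$z=u$ gives $1\le\sum_{h\ge h_0}\lambda'(h)2^{-h/L}$, and this series converges.
\end{enumerate}

\subparagraph*{Step 1: Straightening}
Start with $R=P$. As long as there are $i<j$ with $h:=d(R(i),R(j))\le r$ and
$j-i>2h$, replace $R[i,j]$ by a geodesic. The process terminates with a path $R$
that has the same endpoints as $P$ and satisfies
\begin{equation}\label{eq:taut}
d(R(i),R(j))\ge\min\{r+1,\ |i-j|/2\}.
\end{equation}

We apply the device with $W_i=\{P(i)\}$ and $L=3r$. Each point of the current
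path carries a supporting set, and the elements of earlier sets are smaller than
those of later sets. In a replacement, the $l$-th inner point of the geodesic
receives the union of the sets of the deleted points $R(i+2l-1)$ and $R(i+2l)$.
This is permitted by (S1). By (S2), there is finally a strictly increasing map
$\varphi$ such that $d(R(i),P(\varphi(i)))$ is bounded. By tameness, its image
has bounded gaps in $[0,m]$. Thus $R$ and $P$ follow each other in order and at
bounded distance.

\subparagraph*{Step 2: Pieces}
Let $O=\{z\in G\mid d(z,R)\ge10\omega\}$. A \emph{port} of a set $U\subseteq O$
is an index $p$ with $d(R(p),U)=10\omega$.

Follow the arm from $x$ to $P(s)$ and then a shortest path to $R$, stopping at
the first point with distance $10\omega$ from $R$. This gives a path
$E\subseteq O$ with a port $p_0$. On the arm, the distance from $P$ equals the
distance from $P(s)$. Hence $|\varphi(p_0)-s|$ is bounded. In the same way, $y$
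gives a path $E'\subseteq O$ with a port $p_1$ such that $|\varphi(p_1)-s'|$ is
bounded.

Let $p_0\le i\le p_1+200\omega$. For large $D$, tameness shows that both
endpoints of $R$ have distance greater than $\delta_r+2r+1$ from $R(i)$. By
\cref{lem:regions}, they lie in one component of $G\setminus B(R(i),r)$. By
\eqref{eq:taut}, this component also contains $R(i-2r-1)$ and $R(i+2r+1)$. Up to
translation, there are only finitely many such configurations of three points.
So these two points are joined by a path of bounded length that avoids
$B(R(i),r)$.

If a point of this path is within distance $10\omega$ of $R(j)$, then
$|j-i|>690\omega$. Call it a \emph{left} point if $j<i$ and a \emph{right} point
if $j>i$. By \eqref{eq:taut}, left and right points are neither equal nor
adjacent. The subpath from the last left point to the next right point is thus a
path $Q_i\subseteq O$ with one port below $i-690\omega$ and one above
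$i+690\omega$.

To \emph{complete} a subset of $O$, we add for each of its points $u$ with
$d(u,R)\le40\omega$ the part of a shortest path from $u$ to $R$ that lies in
$O$. A completed set has the following property, which is preserved by unions:
\begin{equation}\label{eq:feet}
\text{each of its points $u$ with $d(u,R)\le40\omega$ is within $40\omega$ of
$R(p)$ for some port $p$.}
\end{equation}
The completions of $E$, $E'$, and the $Q_i$ are the \emph{pieces}.

\subparagraph*{Step 3: Blobs}
Initially, each piece is a \emph{blob}. As long as two blobs are joined by a
path in $O$ of length at most $30\omega$, replace them by their union with the
completion of this path. The process terminates. Blobs are connected and satisfy
\eqref{eq:feet}.

Each $Q_i$ lies within bounded distance of $P(\varphi(i))$. So the device
applies to the family of pieces, with a gauge that does not depend on $P$ and
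with $L=60\omega$. By (S1), the points of a blob are supported by its own
pieces. By (S2), \emph{each blob lies within bounded distance of its own
pieces}.

Suppose a ball of radius $15\omega$ meets two blobs. It is not contained in $O$,
so all of its points are within distance $40\omega$ of $R$. By \eqref{eq:feet},
the two blobs have ports $p,p'$ with $d(R(p),R(p'))\le110\omega$. Then
\eqref{eq:taut} gives
\begin{equation}\label{eq:ports}
|p-p'|\le220\omega.
\end{equation}

\subparagraph*{Step 4: A chain of blobs}
For a blob, let $a$ be its least port and $b$ its greatest port, except that
$b=\infty$ for the blob containing $y$. We choose blobs $U_1,U_2,\ldots$, with
numbers $a_j,b_j$, until we reach the one containing $y$. Let $U_1$ contain $x$.
Among the blobs with $a\le b_j-200\omega$, let $U_{j+1}$ be one with maximal
$b$. If $b_j\ge p_1+200\omega$, the blob containing $y$ is a candidate.
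Otherwise, the blob containing $Q_{b_j}$ is one. Hence
\begin{equation}\label{eq:chain}
a_{j+1}\le b_j-200\omega,\qquad b_{j+1}\ge b_j+600\omega.
\end{equation}
By the maximal choice of $U_{j+2}$, we also have
\begin{equation}\label{eq:three}
a_i>b_{j+1}-200\omega\ge b_j+400\omega\qquad\text{for }i\ge j+3.
\end{equation}
In view of \eqref{eq:ports}, \emph{no ball of radius $15\omega$ meets four of
the $U_j$}.

\subparagraph*{Step 5: Clusters}
A \emph{small joint} is a geodesic of length at most $2\omega$ between two
different $U_j$. A \emph{large joint} is a ball of radius $3\omega$ that meets
three of the $U_j$. A \emph{cluster} is a component of the union of all $U_j$
and all joints. Small joints have distance at least $9\omega$ from $R$, and
clusters have distance at least $4\omega$. A \emph{leg} of $U_j$ is a geodesic
of length $10\omega$ from $U_j$ to $R$.

Let $K,K'$ be different clusters. Let $u$ lie in $K$ or on a leg of some
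$U_j\subseteq K$, and let $u'\in K'$. We claim that $d(u,u')>\omega$. Suppose
not.
\begin{itemize}
\item If $u'$ lies in a large joint, then $u$ is within distance $7\omega$ of
some $U_j\subseteq K$. The ball of radius $11\omega$ around the center of the
joint then meets four of the $U_j$, which is impossible. The case that $u$ lies
in a large joint of $K$ is symmetric.
\item Otherwise, if $u'$ lies on a small joint, then $u$ is within distance
$2\omega$ of some $U_j\subseteq K$. Then $B(u',3\omega)$ is a large joint that
connects $K$ and $K'$. The case that $u$ lies on a small joint of $K$ is
symmetric.
\item In the remaining case, $u'$ lies in some $U_i\subseteq K'$ and $u$ is
within distance $\omega$ of some $U_j\subseteq K$. Then a small joint connects
$K$ and $K'$.
\end{itemize}
This proves the claim.

\subparagraph*{Step 6: The two paths}
We choose clusters $K_1,\ldots,K_q$, where $K_1$ contains $U_1$ and $K_q$
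contains $y$. Suppose $y\notin K_l$, and let $j$ be the largest index with
$U_j\subseteq K_l$. Put $i=j+2$ if $U_{j+2}$ exists and
$a_{j+2}\le b_j-100\omega$. Put $i=j+1$ otherwise. Let $K_{l+1}$ be the cluster
of $U_i$, and set $\beta_l=b_j$ and $\alpha_{l+1}=a_i$. The largest indices
increase, so the clusters $K_l$ are distinct.

By \eqref{eq:chain}, \eqref{eq:three}, and the rule for $i$, we have
\[
\alpha_{l+1}+100\omega\le\min\{\beta_l,\alpha_{l+2}\},\qquad
\beta_l+400\omega\le\min\{\beta_{l+1},\alpha_{l+3}\},
\]
where undefined terms are omitted. Let $\beta_0$ and $\alpha_{q+1}$ be the first
and the last index of $R$. For $0\le l<q$, let $R_l$ be the subpath of $R$
between $\beta_l$ and $\alpha_{l+2}$. The inequalities show that these subpaths
occur in order, with gaps of at least $100\omega$ indices. By \eqref{eq:taut},
any two of them have distance at least $50\omega$.

Connect $R_l$ to $K_l$ by a leg at $\beta_l$, and to $K_{l+2}$ by a leg at
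$\alpha_{l+2}$, whenever these clusters exist. The $K_l$ and $R_l$ with even
$l$, together with their legs, form a connected set containing $P(0)$. Those
with odd $l$ form a connected set containing $x$. One of the two sets contains
$y$, and the other contains $P(m)$. By Step~5 and the distance between the
$R_l$, the two sets have distance greater than $\omega$. We take a path in each.

It remains to locate these paths. The pieces $Q_i$ are within bounded distance
of the core. The piece $E$ belongs to $K_1$, and $E'$ belongs to $K_q$. By
Step~3, each $K_l$ thus lies within bounded distance of the core, to which we
add the arm of $x$ if $l=1$ and the arm of $y$ if $l=q$. Points of these two
arms that are close to $R$ are close to the core. By tameness, $\varphi(p)$ is
therefore within bounded distance of $[s,s']$ for every port $p$ of a blob.
Since $\varphi$ is increasing, each $R_l$ lies within bounded distance of the
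core, to which we add the arm of $P(0)$ if $l=0$ and the arm of $P(m)$ if
$l=q-1$. This completes the proof.\qed

\section{Proof of \cref{lem:junction}}\label{app:junction}

Let $R_1,R_2,R_3$ be the rays of $\xi_1,\xi_2,\xi_3$.

\subparagraph*{One-ended groups}
Here, each $P_i$ will be a tail of $R_i$, so the gauge of the ray serves as
$\lambda_{\xi_i}$. A \emph{rung} between $R_i$ and $R_j$ is a path that has
distance at least $\rho$ from both and at least $4\rho$ from the third ray, and
whose two ends have distance exactly $\rho$ from $R_i$ and $R_j$, respectively.

Outside a sufficiently large ball, the $10\rho$-neighborhoods of the rays are
disjoint. Since $G$ is one-ended, the tails of the rays are connected outside
every ball. Cut such connecting paths at their visits to the
$4\rho$-neighborhoods of the rays. Keep the portions between different
neighborhoods, and extend each by $3\rho$ edges along shortest paths to the two
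rays. This produces rungs that connect all three rays. After renumbering, there
are thus rungs between $R_1$ and $R_2$, and between $R_2$ and $R_3$, outside
every ball.

We make the following choices in order, each sufficiently far out in comparison
with $\rho$ and the preceding ones.
\begin{enumerate}
\item Choose an index $i_0$. Let $P_1=R_1[i_0,\infty)$ and
$P_3=R_3[i_0,\infty)$. The first side runs from $a_1$ back along $R_1$ to $1$,
and then along $R_3$ to $a_3$.
\item Choose a rung between $R_1$ and $R_2$. Call its end near $R_1$ the point
$x_1$. Join its other end by a geodesic of length $\rho$ to a point $R_2(j)$.
\item Choose an index $i_2>j$ and let $P_2=R_2[i_2,\infty)$. The second side
runs from $x_1$ along the rung, the geodesic, and $R_2[j,i_2]$ to $a_2$.
\item The third side is a rung between $R_2$ and $R_3$, with ends $x_2$ and
$x_3$.
\end{enumerate}
Let $P_i(s_i)$ be a point of $R_i$ nearest to $x_i$. Then (J1) holds. The
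definition of rungs and the divergence of the rays give (J2). They also give the
distances between the $P_i$, between $P_1$ and the third side, and between $P_3$
and the second side. Every other distance in (J3) and (J4) is between a finite
set and a set that was chosen later and far from it.

\subparagraph*{The remaining groups}
Let $C=C_m$ for a large $m$, with marked points $z_i=z_{m,i}$ in cyclic order.
By \cref{lem:regions}, $C$ lies in $X_{r_i}$. The point $z_i$ is joined in
$X_{r_i}$ to some $h_i\in H_{r_i}$ by a path whose length is bounded in terms of
$r_i$. Let $R_i'$ be this path followed by $h_iR_i$.

Since $z_i^{-1}C\subseteq Z$, \cref{lem:generic} yields a gauge $\lambda_i$,
depending only on $\xi_i$, such that
\begin{equation}\label{eq:leave}
d(R_i'(\ell),C)\le h\quad\text{implies}\quad\ell\le\lambda_i(h).
\end{equation}
Hence there is an $L_0\ge\rho$, independent of $m$, such that all points of $C$
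within distance $4\rho$ of $R_i'$ are within distance $L_0$ of $z_i$. Similarly,
$z_i^{-1}z_j\in Z$. So if $d(R_i'(\ell),R_j'(\ell'))\le4\rho$ for $i\ne j$, then
\cref{lem:generic} bounds $\ell$ and $\ell'$ independently of $m$. For large
$m$, this is impossible, because $z_i$ and $z_j$ are far apart.

Let $a_i$ be the point of $C$ that lies $L_0+5\rho$ edges before $z_i$. Let
$P_i$ run along $C$ from $a_i$ to $z_i$ and then along $R_i'$. Its initial part
is a geodesic. If a point of this part is within distance $h$ of $R_i'(\ell)$,
then $\ell\le\lambda_i(h)$ by \eqref{eq:leave}, and the point is within distance
$\ell+h$ of $z_i$. Since the ray is tame, $P_i$ is therefore tame for a gauge
that depends only on $\xi_i$.

On the part of $C$ from $z_i$ to $a_{i+1}$, with indices modulo $3$, let $x_i$
be the last point within distance $\rho$ of $P_i$. Let $P_i(s_i)$ be a point of
$P_i$ nearest to $x_i$. The sides are the parts of $C$ from $x_i$ to $a_{i+1}$.
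Then (J1) and (J2) hold. For large $m$, the point $x_i$ is within distance $L_0$
of $z_i$, and so $P_i(s_i)$ is within distance $L_0+\rho$ of $z_i$. The side
ending in $a_i$ has distance $L_0+5\rho$ from $z_i$. Together with the choice of
$L_0$, this gives (J3). Finally, (J4) follows from the isometry of $C$, the
choice of $L_0$, and the distance between the $R_i'$.\qed

\end{document}
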